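\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T^3}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\boldsymbol e_3}
\newcommand{\ep}{\varepsilon}
\newcommand{\mk}{\mathsf k}
\newcommand{\mm}{\mathsf m}
\newcommand{\mn}{\mathsf n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\ind}{\mathbf 1}
\newcommand{\step}[1]{\par\medskip\noindent\underline{\textbf{#1}}\par\nobreak\smallskip}

\begin{document}
\title[Near resonances and the wave kinetic equation]{Near resonances and the wave kinetic equation for rapidly rotating fluids on a 3-torus}
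\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the energy transfer law of inertial wave turbulence from the rotating Navier--Stokes and Euler equations. The data are Gaussian, with energy of order one per unit volume, the Rossby number is $\ep$, and the torus has arbitrary side lengths, none shorter than $\ep^{-2}$. With high probability the solution stays smooth far beyond the turnover time $\ep^{-1}$, and its spectrum changes at the rate given by the three-wave collision operator. Up to logarithms of the volume, the result reaches the kinetic time $\ep^{-2}$ when the viscosity is of order $\ep^2$, and the time $\ep^{-3/2}$ without viscosity. At leading order the transfer is carried entirely by near resonances. The proof replaces Feynman diagrams by a recursion for the derivative of the solution with respect to its random data.
\end{abstract}
\maketitle

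\section{Introduction}

Let $\T=\prod_{i=1}^3\R/2\pi L_i\mathbb Z$ be a flat torus of volume $V$. We study zero-mean solutions of the rotating Navier--Stokes system
\begin{equation}\label{NS}
\partial_tu+\e\times u+\ep\,u\cdot\nabla u-\nu\Delta u=-\nabla\pi,\qquad \nabla\cdot u=0,
\end{equation}
where $\e=(0,0,1)$, including the Euler case $\nu=0$. Time is measured in units of the inverse Coriolis parameter, so $\ep$ is the Rossby number and $\ep/\nu$ is the Reynolds number. Throughout,
\begin{equation}\label{regime}
0\le\nu\le\ep^2,\qquad L:=\min_iL_i\ge\ep^{-2},\qquad \ell:=\lceil\log V\rceil .
\end{equation}
No arithmetic condition is placed on the $L_i$.

System \eqref{NS} is the unstratified case of the Boussinesq system studied by Cheng and Sakellaris \cite{CS2}. In \cite{CS1,CS2} they retain only the nearly resonant triads. They show that the resulting models are globally well posed, and that these approximate the true flow for one turnover time, which here is $\ep^{-1}$. The physical interest of near resonances lies in the energy that they transfer over much longer times. Wave turbulence theory predicts that this transfer obeys a kinetic equation, on the time scale $\ep^{-2}$. Our aim is to obtain that law from \eqref{NS} itself, with no truncation and no added noise.

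\subsection{Near resonant interactions and the collision operator}

A \emph{mode} is a pair $\mk=(k,\sigma)$ with $k\ne0$ and $\sigma=\pm$. We put
\[
-\mk=(-k,\sigma),\qquad \lambda_\mk=\sigma|k|,\qquad \omega_\mk=\sigma k_3/|k| ,
\]
and choose unit vectors $h_\mk\in\mathbb C^3$ with $ik\times h_\mk=\lambda_\mk h_\mk$ and $h_{-\mk}=\overline{h_\mk}$. Divergence-free, zero-mean fields have the helical expansion
\[
u=V^{-1/2}\sum_\mk u_\mk h_\mk e^{ik\cdot x},\qquad k\in\textstyle\prod_iL_i^{-1}\mathbb Z\setminus\{0\},
\]
and $\omega_\mk$ is the frequency of the inertial wave $\mk$. A \emph{triad} consists of three modes $\mk,\mm,\mn$ with $k+m+n=0$. Its detuning and its geometric factor are
\begin{equation}\label{PhiG}
\Phi=\omega_\mk+\omega_\mm+\omega_\mn,\qquad G=\det(h_\mk,h_\mm,h_\mn),\qquad
|G|^2=\frac{|k\times m|^2(\lambda_\mk+\lambda_\mm+\lambda_\mn)^2}{8|k|^2|m|^2|n|^2}.
\end{equation}
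Given a spectrum $E_\mk=E(k,\sigma)$, set
\begin{equation}\label{J}
J=|G|^2(\lambda_\mm-\lambda_\mk)\big[(\lambda_\mm-\lambda_\mk)E_\mk E_\mm+(\lambda_\mn-\lambda_\mm)E_\mn E_\mm+(\lambda_\mk-\lambda_\mn)E_\mn E_\mk\big].
\end{equation}
The kinetic equation for inertial waves \cite{Gal,CRG} is
\begin{equation}\label{WKE}
\partial_tE_\mn=\ep^2\cC(E)_\mn-2\nu|n|^2E_\mn,\qquad
\cC(E)_\mn=\frac1{8\pi^2}\sum_{\pm,\pm}\int_{\{k\in\R^3:\ \Phi=0\}}J\,\frac{dS(k)}{|\nabla_k\Phi|}.
\end{equation}
Here $m=-n-k$, and the sum runs over the signs of $\mk$ and $\mm$. Lemma \ref{density} shows that the integral makes sense when $n_3\neq0$.

Fix nonnegative even functions $E(\cdot,\pm)\in C_c^\infty(\R^3)$ that vanish at the origin and are supported in $|k|\le R$, with $R\ge1$. We take the initial data
\begin{equation}\label{data}
u_\mk(0)=\sqrt{E_\mk}\,g_\mk ,
\end{equation}
where the $g_\mk$ are standard complex Gaussians, independent apart from the relation $g_{-\mk}=\overline{g_\mk}$. The velocity is then of order one throughout $\T$, and the total energy is of order $V$.

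\subsection{Main results}

Our results hold up to the time
\begin{equation}\label{Tstar}
T_*=\ell^{-44}\,\ep^{-3}\max\{\nu,\ep^3\}^{1/2},
\end{equation}
which we assume to be at least $1$. Thus $T_*=\ell^{-44}\ep^{-2}$ if $\nu=\ep^2$, and $T_*=\ell^{-44}\ep^{-3/2}$ if $\nu=0$. We have not optimized the power of $\ell$.

\begin{theorem}\label{existT}
There is $\ep_0=\ep_0(E)>0$ such that the following holds under \eqref{regime} for $0<\ep\le\ep_0$. On an event $\cG$ of probability at least $1-\ell^{-\ell}$, the solution of \eqref{NS}, \eqref{data} is smooth on $[0,T_*]$. Moreover, for every mode $\mn$ and all $1\le t\le T_*$,
\begin{equation}\label{apriori}
\big|\E\big[\ind_\cG|u_\mn(t)|^2\big]-E_\mn\big|\le C(E)\,\ell^{23}\ep^2t .
\end{equation}
\end{theorem}

The second theorem identifies the change in the spectrum. Put
\[
\mathrm{Err}(t)=\ell^{43}\ep^2t+t^{-1/5}.
\]
Since $\ell^{43}\ep^2T_*\le\ell^{-1}$, this is small throughout the range $1\ll t\le T_*$.

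\begin{theorem}\label{kineticT}
In the setting of Theorem \ref{existT}, let $\eta>0$ and $1\le t\le T_*$. The implied constants below depend only on $E$ and $\eta$.

\emph{(i)} For every mode with $|n_3|\ge\eta$,
\[
\E\big[\ind_\cG|u_\mn(t)|^2\big]=E_\mn+t\big(\ep^2\cC(E)_\mn-2\nu|n|^2E_\mn\big)+O\big(\ep^2t\,\mathrm{Err}(t)\big).
\]

\emph{(ii)} Let $\psi_\mn\in[-1,1]$ be supported where $\eta\le|n_3|\le|n|\le\eta^{-1}$. With probability at least $1-3\ell^{-\ell}$,
\[
\frac1V\sum_\mn\psi_\mn\big(|u_\mn(t)|^2-|u_\mn(0)|^2\big)=\frac tV\sum_\mn\psi_\mn\big(\ep^2\cC(E)_\mn-2\nu|n|^2E_\mn\big)+O\big(\ep^2t\,\mathrm{Err}(t)\big).
\]
\end{theorem}

Part (ii) says that the law is visible in a single realization. When $\nu\ll\ep^2$, the viscous term is negligible compared with the collision term. For instance, $\nu=\ep^2/\ell$ gives the inviscid kinetic law up to the time $\ell^{-45}\ep^{-2}$.

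The proof also shows which triads are responsible for the transfer. Let $F_t(y)=4y^{-2}\sin^2(ty/2)$. For a bandwidth $\delta\in[0,\infty]$, define the lattice sum
\begin{equation}\label{Cdelta}
\cC^{t,\delta}_\mn=\frac1{2Vt}\sum_{k+m+n=0,\ |\Phi|\le\delta}J\,F_t(\Phi),
\end{equation}
taken over $\mk$ and $\mm$. The collision term in Theorem \ref{kineticT} arises as $\cC_\mn^{t,\infty}$.

\begin{theorem}\label{bandT}
For $|n_3|\ge\eta$, $t\ge1$ and $\delta\in[0,\infty]$,
\[
\cC^{t,\delta}_\mn=\Theta(\delta t)\,\cC(E)_\mn+O\big(t^{-1/5}+t/L\big),\qquad \Theta(s)=\frac1{2\pi}\int_{-s}^sF_1(y)\,dy ,
\]
with a constant depending only on $E$ and $\eta$.
\end{theorem}

We have $\Theta(0)=0$ and $\Theta(\infty)=1$. Exact resonances therefore contribute nothing at leading order, whatever the aspect ratios. A bandwidth $\delta$ captures the whole transfer when $\delta t\gg1$.

\begin{remark}
The results stop short of a fixed fraction of the kinetic time. As in \cite{BGHS,CG,DH1,Ma}, they verify \eqref{WKE} to first order in $\ep^2t$, and not its full nonlinear evolution. For the modes with $n_3=0$ we prove only \eqref{apriori}. Stratification is not covered. In that case the number of mixed near resonances can be of order $\sqrt\delta$, by \cite{CS2}, whereas our argument uses a bound linear in $\delta$ up to logarithms.
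\end{remark}

The main point of the proof is a self-improving estimate. Suppose that a random field has a small derivative with respect to the Gaussian variables $g_\mk$. Then multiplication by that field obeys the same operator bound as multiplication by a Gaussian field. For the latter, a count of near resonances shows that the effect over a time $T$ is of size $\sqrt T$ rather than $T$. This operator bound in turn controls the derivative of the next Picard iterate. Hence all iterates up to order $\ell$ are bounded by one scalar recursion. The loss of derivatives in \eqref{NS} is then handled by a Galerkin approximation with an exponentially small defect, followed by a stability estimate.

\subsection{Literature review}

The exact resonance theory for \eqref{NS} on tori is due to Babin, Mahalov and Nicolaenko \cite{BMN}; see also \cite{KY}. It concerns a fixed box and a fixed Reynolds number as $\ep\to0$. The role of near resonances was examined numerically in \cite{SL}. The helical description of triads is that of Waleffe \cite{Wal}. The kinetic theory was developed formally in \cite{Gal,CRG} and tested experimentally in \cite{MBGC}. To our knowledge, it had not been derived from \eqref{NS} beyond the turnover time.

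For the cubic Schr\"odinger equation, derivations below the kinetic time were given in \cite{BGHS,CG,DH1}, and Deng and Hani reached and passed that time in \cite{DH2,DH3}. Staffilani and Tran \cite{ST} treated a lattice three-wave model with noise. The closest result to ours is that of Ma \cite{Ma}, for the viscous Zakharov--Kuznetsov equation. It comes within an arbitrarily small power of the kinetic time, using diagrams, and requires $\nu T\gtrsim1$ on the interval $[0,T]$ considered. Here $\nu T_*\ll1$. Among quasilinear problems, Deng, Ionescu and Pusateri \cite{DIP} proved long-time existence for random gravity water waves, and L\"u \cite{Lu} studied the MMT model. Propagation of chaos for the Euler equations is considered in \cite{dS}.

Several tools are borrowed. Our function spaces are of Bourgain type \cite{Bou}, and the analytic weights follow \cite{FT}. The Gaussian inequalities come from \cite{Pis,LP,Buc}. Related bounds for random matrices and tensors appear in \cite{HT,DNY}. The use of Gaussian derivatives to avoid diagrams has a precedent in singular stochastic PDEs \cite{LOTT}. As in \cite{Ma}, the derivative in the nonlinearity offsets a degenerate count at low frequency. The passage from lattice points to volumes is that of \cite{Dav,CS2}. The volume bound of Lemma \ref{volume} extends the one in \cite{CS1} to all levels of $\Phi$ and all orderings of the wavenumbers, at the cost of one logarithm.

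Sections \ref{notationS} and \ref{prelimS} fix the notation and collect the linear and Gaussian estimates. Section \ref{convS} proves the abstract operator bound, and Section \ref{countS} counts near resonances. The theorems are proved in Section \ref{proofS}.

\section{Notation}\label{notationS}

Constants $C,c>0$ depend only on $E$, and on $\eta$ where that parameter is present. We always take $\ep$ small, so that $\ell$ is large. In particular, $\ell^{-\ell}$ is smaller than any fixed negative power of $V$. The Sobolev and Bernstein constants of $\T$ are uniform, because $L\ge1$. Every nonzero lattice vector has $|k|\ge V^{-1}$. We set
\[
\Lambda=R\ell,\qquad p=2\ell^2,\qquad \hat k=k/|k|,\qquad |D|=(-\Delta)^{1/2}.
\]

The real and imaginary parts of the $g_\mk$ with $|k|\le R$ form, after normalization, a standard Gaussian vector $g\in\R^d$, with $d\le CV$ and $|g|^2=\sum_{|k|\le R}|g_\mk|^2$. We write $\|\cdot\|_r$ for the $L^r$ norm on the probability space. For a polynomial $F$ from $\R^d$ to a Banach space, we put
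\[
K_F(g)=\sup_{|h|\le1}\|DF(g)h\| .
\]
We call $F$ \emph{centered} if $\E F(g)=0$. The Hilbert--Schmidt norm is denoted by $\|\cdot\|_{HS}$.

\section{Preliminaries}\label{prelimS}

\subsection{The linear problem and the bilinearity}

Let $\mathcal P$ be the Leray projection, and put
\[
\cA u=\mathcal P(\e\times u)-\nu\Delta u,\qquad B(u,v)=\tfrac12\mathcal P\,\nabla\cdot(u\otimes v+v\otimes u).
\]
Then \eqref{NS} reads $\partial_tu+\cA u+\ep B(u,u)=0$, and $(\cA u)_\mk=(-i\omega_\mk+\nu|k|^2)u_\mk$. From $B(u,u)=-\mathcal P(u\times\operatorname{curl}u)$ we obtain
\begin{equation}\label{B}
B(u,v)_\mn=-\frac1{2\sqrt V}\sum_{k+m+n=0}C_{\mn\mk\mm}\,u_{-\mk}v_{-\mm},\qquad C_{\mn\mk\mm}=(\lambda_\mm-\lambda_\mk)\overline G .
\end{equation}
The divergence form of $B$ shows that $|C_{\mn\mk\mm}|\le2|n|$. To check the formula for $|G|^2$ in \eqref{PhiG}, let $\boldsymbol a$ be a unit normal to the triad. Up to a phase, $h_\mk=(\boldsymbol a+i\sigma\hat k\times\boldsymbol a)/\sqrt2$, and it suffices to expand the determinant.

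\subsection{Function spaces}

Fix $T\in[1,L]$ and put $\gamma=1/T$. Define the weights
\[
w(\tau)=\min\big\{\gamma+|\tau|,\,(\gamma+|\tau|)^{3/4}\big\},\qquad W(k,\tau)=w(\tau)+\gamma|k|^2 .
\]
Direct integration gives
\begin{equation}\label{wint}
\int\frac{w\,d\tau}{(\gamma+|\tau|)^2}\le C\ell,\qquad \int w^{-2}d\tau\le C\gamma^{-1},\qquad \int w^{-3/2}d\tau\le C\gamma^{-1/2}.
\end{equation}
For a divergence-free, zero-mean field $u$ on $\R\times\T$, let $\widehat u_\mk(\tau)$ be the unitary Fourier transform of $e^{-i\omega_\mk t}u_\mk(t)$. We use the norms
\[
\|u\|_X^2=\sum_\mk\int\frac{W}{|k|}|\widehat u_\mk|^2d\tau,\qquad
\|f\|_{X'}^2=\sum_\mk\int\frac{|\widehat f_\mk|^2}{|k|W}d\tau,\qquad
\|u\|_Y=\|u\|_X+\sup_t\|u(t)\|_{\dot H^{-1/2}} .
\]
Fix $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. For $f$ vanishing when $t<0$, put
\[
\cD f(t)=\chi(\gamma t)\int_0^te^{-(t-s)\cA}\chi(\gamma s)f(s)\,ds,\qquad u^1(t)=\chi(\gamma t)\ind_{t\ge0}\,e^{-t\cA}u(0).
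\]

\begin{lemma}\label{duhamel}
If $f$ has wavevectors in $|k|\le\Lambda$, then $\|\cD f\|_Y\le C\ell^2\|f\|_{X'}$. Moreover, $\|u^1\|_Y\le C\ell^{1/2}|g|$.
\end{lemma}

\begin{proof}
Since $W(k,\tau+\tau')\le W(k,\tau)(1+|\tau'|/\gamma)$, multiplication by $\chi(\gamma t)e^{\pm\gamma t}$ is bounded on $X$, $X'$ and $Y$, uniformly in $\gamma$. It is therefore enough to estimate the operator that divides $\widehat f_\mk$ by $i\tau+\gamma+\nu|k|^2$.

This symbol has modulus at least $(\gamma+|\tau|)/\sqrt2$, while $W\le2\Lambda^2w$ for $|k|\le\Lambda$. This gives the bound in $X$. The bound at a fixed time follows from the Cauchy--Schwarz inequality in $\tau$ and \eqref{wint}.

For $u^1$, use \eqref{wint} again, with $|k|\le R$. We also have $\|u(0)\|_{\dot H^{-1/2}}\le C|g|$, because $E_\mk\le C|k|$.
\end{proof}

\subsection{Two Gaussian inequalities}

Let $g'$ be an independent copy of $g$. Pisier's inequality \cite[Theorem 2.2]{Pis} states that a polynomial $F$ with values in any Banach space satisfies
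\begin{equation}\label{pisier}
\|F(g)-\E F\|_r\le\tfrac\pi2\|DF(g)g'\|_r,\qquad r\ge1 .
\end{equation}
Conditioning on $g$ gives two consequences:
\begin{align}
\|F-\E F\|_r&\le C\sqrt{d+r}\,\|K_F\|_r&&\text{in general},\label{crude}\\
\|F-\E F\|_r&\le C\sqrt r\,\|K_F\|_r&&\text{if $F$ takes values in $\mathbb C$ or $\mathbb C^3$}.\label{scalar}
\end{align}
We also use the noncommutative Khintchine inequality \cite{LP,Buc}. For an even integer $p$ and operators $A_1,\dots,A_d$ in the Schatten class $S_p$,
\begin{equation}\label{nck}
\Big(\E\Big\|\sum_ig_i'A_i\Big\|_{S_p}^p\Big)^{1/p}\le C\sqrt p\,\max\Big\{\Big\|\Big(\sum_iA_i^*A_i\Big)^{1/2}\Big\|_{S_p},\Big\|\Big(\sum_iA_iA_i^*\Big)^{1/2}\Big\|_{S_p}\Big\}.
\end{equation}

\section{Restricted convolution with a random factor}\label{convS}

The next lemma bounds a trilinear form when one of its arguments is a nonlinear function of $g$. Only the first derivative of that function enters. In the application, the constant $\alpha$ is a count of near resonances.

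\begin{lemma}\label{abstract}
Let $\cT$ be a trilinear form on a complex Hilbert space $\mathcal H$, with
\[
\|\cT(\cdot,y,\cdot)\|_{HS}\le\alpha\|y\|,\qquad\|\cT(\cdot,\cdot,z)\|_{HS}\le\alpha\|z\|,\qquad\|\cT(x,\cdot,\cdot)\|_{HS}\le\beta\|x\| .
\]
Let $F:\R^d\to\mathcal H$ be a centered polynomial. Then the norm of the bilinear form $\cT(F,\cdot,\cdot)$ satisfies, for $1\le r\le p$,
\[
\big\|\,\|\cT(F,\cdot,\cdot)\|\,\big\|_r\le C\sqrt p\,\alpha\,(d\beta^2/\alpha^2)^{1/p}\,\|K_F\|_r .
\]
\end{lemma}

\begin{proof}
Fix $g$, and let $A_i$ be the operator associated with $\cT(\partial_iF(g),\cdot,\cdot)$. The complex linear extension of $DF(g)$ has norm at most $\sqrt2K_F$. Composition with a bounded map multiplies a Hilbert--Schmidt norm by at most the norm of that map. Hence
\[
\sum_i\|\cT(\partial_iF,y,\cdot)\|^2\le2K_F^2\,\|\cT(\cdot,y,\cdot)\|_{HS}^2\le2K_F^2\alpha^2\|y\|^2,
\]
and the same holds with the last two arguments exchanged. Thus $\sum A_i^*A_i$ and $\sum A_iA_i^*$ have norm at most $2K_F^2\alpha^2$. Their trace is at most $dK_F^2\beta^2$.

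For a positive operator $Q$ we have $\|Q^{1/2}\|_{S_p}^p\le\|Q\|^{p/2-1}\operatorname{tr}Q$. So \eqref{nck} gives
\[
\big(\E_{g'}\|\cT(DF(g)g',\cdot,\cdot)\|^r\big)^{1/r}\le C\sqrt p\,\alpha\,(d\beta^2/\alpha^2)^{1/p}K_F(g).
\]
Now apply \eqref{pisier} to the centered polynomial $\cT(F,\cdot,\cdot)$, with values in the space of bounded bilinear forms.
\end{proof}

\section{Counting near resonant interactions}\label{countS}

In this section $\mn$ and the signs of $\mk,\mm$ are fixed. We regard $\Phi$ as a function of $k\in\R^3\setminus\{0,-n\}$.

\subsection{Reduction to volumes}

\begin{lemma}\label{lattice}
Let $r\ge1$. Suppose that a Borel set $S\subset\{|k|\le r\}$ meets every line parallel to a coordinate axis in at most $N_0$ intervals. Then
\[
\Big|V^{-1}\#\big(S\cap\textstyle\prod_iL_i^{-1}\mathbb Z\big)-(2\pi)^{-3}|S|\Big|\le CN_0r^2/L .
\]
\end{lemma}

\begin{proof}
On a line in the $i$th direction, $L_i^{-1}$ times the number of lattice points in $S$ differs from the length of the intersection by at most $N_0/L$. Replace the three sums by integrals, one at a time. At each step the other two variables range over a set of measure at most $Cr^2$, in the normalized counting or Lebesgue sense.
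\end{proof}

We apply the lemma only to members of finitely many semialgebraic families. For these, $N_0$ is bounded by an absolute constant, uniformly in the parameters of the family \cite{BCR}.

\subsection{The volume estimate}

\begin{lemma}\label{volume}
For $r\ge1$, $y\in\R$ and $0<\delta\le\frac12$,
\[
\big|\{|k|\le r:\ |\Phi-y|\le\delta\}\big|\le\frac{Cr^4}{\min\{1,|n|\}}\,\delta\log^2\frac1\delta .
\]
\end{lemma}

\begin{proof}
Let $C_0$ be a large absolute constant.

\step{The case $|n|\le C_0r$}
Let $\alpha$ and $\beta$ be the angles that $k$ and $m$ make with $-n$. Let $\phi$ be the azimuth about that axis, and $\boldsymbol e_\phi$ the corresponding unit vector. Then
\[
\hat k=-\hat n\cos\alpha+\boldsymbol e_\phi\sin\alpha,\qquad \hat m=-\hat n\cos\beta-\boldsymbol e_\phi\sin\beta .
\]
The law of sines gives
\begin{equation}\label{sines}
\frac{|k|}{\sin\beta}=\frac{|m|}{\sin\alpha}=\frac{|n|}{\sin(\alpha+\beta)} .
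\end{equation}
It follows that $\partial_\beta|k|=|m|^2/(|n|\sin\alpha)$, and therefore
\[
dk=\frac{|k|^2|m|^2}{|n|}\,d\alpha\,d\beta\,d\phi\le\frac{Cr^4}{|n|}\,d\alpha\,d\beta\,d\phi .
\]

Write $(-\e\cdot\hat n,\ \e\cdot\boldsymbol e_\phi)=b(\cos\vartheta,\sin\vartheta)$. For a suitable origin of $\phi$ we have $b^2=\hat n_3^2+(1-\hat n_3^2)\cos^2\phi$, so that $|\cos\phi|\le b\le1$. In these variables,
\[
\Phi=\omega_\mn\pm b\cos(\alpha-\vartheta)\pm b\cos(\beta+\vartheta).
\]
The function $\cos\alpha+\cos\beta$ is a Morse function on the two-torus. Near its critical points it takes the form $\pm(x_1^2+x_2^2)$ or $x_1x_2$, up to a constant. Hence the preimage of any interval of length $s$ has area at most $Cs\log(2+1/s)$. For fixed $\phi$, the admissible pairs $(\alpha,\beta)$ thus have measure at most
\[
C\min\big\{1,\ \delta\log(1/\delta)/|\cos\phi|\big\}.
\]
Integration in $\phi$ gives the claim.

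\step{The case $|n|>C_0r$}
Fix a sphere $|k|=r'\le r$. As a function of $\hat k\in S^2$, $\Phi$ differs from a constant plus $\pm\hat k_3$ by at most $C/C_0$ in $C^2(S^2)$. Outside two fixed polar caps, its derivative along meridians is bounded away from zero.

In each cap, written in the coordinates $(\hat k_1,\hat k_2)$, the function is uniformly convex or concave and has one critical point. In polar coordinates $(s,\phi)$ about that point, $|\partial_s\Phi|\ge cs$, and the area element is at most $Cs\,ds\,d\phi$.

In both regions the set $\{|\Phi-y|\le\delta\}$ has area at most $C\delta$. The volume is therefore at most $Cr^3\delta$.
\end{proof}

\begin{corollary}\label{count}
For $r\ge1$, $y\in\R$ and $\delta\ge1/L$, the lattice points satisfy
\begin{equation}\label{count1}
V^{-1}\#\{|k|\le r:\ |\Phi-y|\le\delta\}\le\frac{Cr^4\ell^2\delta}{\min\{1,|n|\}} .
\end{equation}
Moreover, for $1\le T\le L$,
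\begin{equation}\label{count2}
\frac1V\sum_{|k|\le\Lambda}\int\frac{d\tau}{w(\tau)\,w(\tau+\Phi+y)}\le\frac{C\Lambda^4\ell^4}{\min\{1,|n|\}} .
\end{equation}
\end{corollary}

\begin{proof}
The first bound follows from Lemmas \ref{lattice} and \ref{volume}; it is trivial for $\delta\ge\frac12$. Next, recall that $|\Phi|\le3$. For $|y'|\le4$, decompose $|\Phi+y'|$ into $O(\ell)$ dyadic ranges, starting from $\gamma$, and use \eqref{count1} on each. For $|y'|>4$ no counting is needed. This yields
\[
\frac1V\sum_{|k|\le\Lambda}\frac1{w(\Phi+y')}\le\frac{C\Lambda^4\ell^3}{\min\{1,|n|\}}\,(1+|y'|)^{-3/4}.
\]
Take $y'=\tau+y$, and use $\int w(\tau)^{-1}(1+|\tau+y|)^{-3/4}d\tau\le C\ell$.
\end{proof}

\subsection{The resonant surface}

On the support of $J$, all three wavenumbers are at most $2R$.

\begin{lemma}\label{density}
Let $\eta\le|n_3|\le|n|\le2R$ and $y_0=\eta/4R$. Then $|\nabla_k\Phi|\ge c$ wherever $|\Phi|\le y_0$ and $|k|,|m|\le2R$. The function
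\[
P(y)=\int_{\Phi=y}J\,\frac{dS}{|\nabla_k\Phi|}
\]
satisfies $|P(0)|\le C$, and $|P(y)-P(0)|\le C|y|^{1/5}$ for $|y|\le y_0$.
\end{lemma}

\begin{proof}
We have $|\omega_\mn|\ge2y_0$. The frequencies $\omega_\mk$ and $\omega_\mm$ lie within $\sqrt2\sin\alpha$ and $\sqrt2\sin\beta$, respectively, of one of the numbers $\pm\omega_\mn$. A sum of three terms $\pm\omega_\mn$ has modulus at least $2y_0$. Hence $|\Phi|\le y_0$ forces $\sqrt2(\sin\alpha+\sin\beta)\ge y_0$, and \eqref{sines} gives $|\hat k\times\hat m|\ge c$.

Let $\boldsymbol e'$ be the projection of $\e$ onto the plane of the triad, so that $|\boldsymbol e'|\ge|\omega_\mn|$. The gradient of $k_3/|k|$ is $(\e-\hat k_3\hat k)/|k|$, which is orthogonal to $k$. Consequently,
\[
|\hat m\cdot\nabla_k\Phi|=\frac{|\boldsymbol e'\times\hat k|\,|\hat k\times\hat m|}{|k|},\qquad
|\hat k\cdot\nabla_k\Phi|=\frac{|\boldsymbol e'\times\hat m|\,|\hat k\times\hat m|}{|m|}.
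\]
Since $|\boldsymbol e'\times\hat k|+|\boldsymbol e'\times\hat m|\ge|\boldsymbol e'|\,|\hat k\times\hat m|$, the lower bound follows.

Now $P(y)$ is the flux of $Z=J\nabla\Phi/|\nabla\Phi|^2$ through the level surface. On $\{|\Phi|\le y_0\}$ the field $Z$ is bounded. By \eqref{PhiG} and \eqref{J} we have $|\nabla J|\le C(|k|^{-1}+|m|^{-1})$. Hence $|\nabla\cdot Z|\le C(|k|^{-2}+|m|^{-2})$, and $\nabla\cdot Z$ is bounded in $L^{4/3}$.

Apply the divergence theorem between two level surfaces, after removing small balls around $0$ and $-n$. The spheres contribute nothing in the limit, since $Z$ is bounded. H\"older's inequality and Lemma \ref{volume} give
\[
|P(y)-P(0)|\le C\big|\{|k|\le2R:\ |\Phi|\le|y|\}\big|^{1/4}\le C|y|^{1/5}.
\]
Together with $\int_{|y|\le y_0}|P|\,dy\le\int|J|\,dk\le C$, this also bounds $P(0)$.
\end{proof}

\section{Proof of the main results}\label{proofS}

\subsection{Proof of Theorem \ref{bandT} (The collision integral)}

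We may assume $|n|\le2R$, since otherwise $J=0$. For fixed signs, $J$ is a sum of three terms $SQ$. Here $S$ is a bounded semialgebraic function on $|k|\le2R$. The factor $Q$ is a product of two values of $E$, so it is smooth in $k$ and supported in that ball. Write
\begin{gather*}
S=\int_0^C(\ind_{S>s}-\ind_{S<-s})\,ds,\qquad Q(k)=\int\partial_1\partial_2\partial_3Q(q)\prod_i\ind_{q_i\le k_i}\,dq,\\
F_t\,\ind_{[-\delta,\delta]}=\int_0^{t^2}\ind_{\{F_t>s\}\cap[-\delta,\delta]}\,ds .
\end{gather*}
The set in the last formula is a union of at most $N(s)$ intervals, where $\int N(s)\,ds\le\int|F_t'|\le Ct^2$. Thus $JF_t(\Phi)\ind_{|\Phi|\le\delta}$ is a superposition, of total weight at most $Ct^2$, of indicators of sets to which Lemma \ref{lattice} applies. We obtain
\[
\cC_\mn^{t,\delta}=\frac1{2(2\pi)^3t}\sum_{\pm,\pm}\int_{|\Phi|\le\delta}JF_t(\Phi)\,dk+O(t/L).
\]
The region $|\Phi|>y_0$ contributes $O(1)$ to the integral. On the remaining region we use the coarea formula, Lemma \ref{density} and $\int F_t(y)|y|^{1/5}dy\le Ct^{4/5}$. The integral equals $2\pi t\,\Theta(\delta t)P(0)+O(t^{4/5})$, and the theorem follows. \qed

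\subsection{The trilinear estimate}

\begin{proposition}\label{key}
Let $1\le T\le L$ and $\xi\in\R$. Let $a$ be a function on triads, with $|a|\le1$ and $a=0$ for $|k|>\Lambda$. Define on $X$ the form
\[
\cT(x,y,z)=V^{-1/2}\sum_{k+m+n=0}a(\mk,\mm,\mn)\int e^{i\xi t}x_\mk(t)y_\mm(t)z_\mn(t)\,dt .
\]
Then every centered polynomial $F:\R^d\to X$ satisfies, for $1\le r\le p$,
\[
\big\|\,\|\cT(F,\cdot,\cdot)\|\,\big\|_r\le C\ell^6\sqrt T\,\|K_F\|_r .
\]
If $F$ has wavevectors in $|k|\le\Lambda$, the same bound holds for $\|B(F,\cdot)\|_{X\to X'}$.
\end{proposition}

\begin{proof}
Identify $X$ with an $L^2$ space through $x\mapsto(W/|k|)^{1/2}\widehat x_\mk(\tau)$. Then $\cT$ is a convolution form on the set
\[
k+m+n=0,\qquad \tau_1+\tau_2+\tau_3+\Phi+\xi=0 .
\]
The squared modulus of its kernel is at most
\[
\frac{|k||m||n|}{V\,W(k,\tau_1)W(m,\tau_2)W(n,\tau_3)} .
\]
The variables $(\mk,\tau_1)$ and $(\mm,\tau_2)$ determine $(\mn,\tau_3)$, up to the sign of $\mn$. Hence $\|\cT(\cdot,\cdot,z)\|_{HS}^2\le C\|z\|_X^2\sup_{\mn,\tau_3}\Sigma$, where
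\[
\Sigma=\frac{|n|}{W(n,\tau_3)}\,\frac1V\sum_{\mk,\mm:\ a\ne0}|k||m|\int\frac{d\tau_1}{W(k,\tau_1)W(m,\tau_2)} .
\]
The other two Hilbert--Schmidt norms obey the analogous formulas. Since $W(n,\tau_3)\ge\gamma(1+|n|^2)$, the count \eqref{count2} gives
\[
\Sigma\le\frac{|n|\,\Lambda(\Lambda+|n|)}{\gamma(1+|n|^2)}\cdot\frac{C\Lambda^4\ell^4}{\min\{1,|n|\}}\le C\ell^{10}T .
\]
The same bound holds with $\mm$ fixed instead of $\mn$.

Split $a$ according to whether $|m|\le V^{10}$ or not. For the first part, the sum with $(\mk,\tau_1)$ fixed is at most $V^C$, by \eqref{wint}. Lemma \ref{abstract} then applies with $\alpha=C\ell^5\sqrt T$ and $\beta=V^C$. Since $V^{C/p}\le C$, it gives the stated bound.

For the second part, \eqref{wint} yields $\int W(m,\tau)^{-2}d\tau\le C\gamma^{-1}|m|^{-1}$. The Cauchy--Schwarz inequality in $\tau_1$ then gives
\[
\Sigma\le C\Lambda^5\gamma^{-2}V^{-5}\le CV^{-3}.
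\]
This part of $\cT(F,\cdot,\cdot)$ therefore has norm at most $CV^{-3/2}\|F\|_X$, which is acceptable by \eqref{crude}.

Finally, $X'$ is the dual of $X$ under the pairing $\sum_\mn|n|^{-1}\int f_{-\mn}z_\mn\,dt$. By \eqref{B} and $|C_{\mn\mk\mm}|\le2|n|$, the pairing of $B(F,y)$ with $z$ is a form of the above type.
\end{proof}

\subsection{Estimates on the Picard iterates}

Define
\[
u^j=-\cD\sum_{i=1}^{j-1}B(u^i,u^{j-i}),\qquad 2\le j\le\ell .
\]
Each $u^j$ is a homogeneous polynomial of degree $j$ in $g$, with values in $Y$, and has wavevectors in $|k|\le jR\le\Lambda$. On $[0,T]$ these are the usual terms of the Picard expansion, and there they do not depend on $T$.

Translations in $x$ preserve the law of the data and commute with the recursion. Hence $\E u^j$ is independent of $x$. Since $u^j$ has zero spatial mean, it is centered.

\begin{proposition}\label{picard}
Let $1\le T\le L$. With derivatives measured in $Y$,
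\[
\|K_{u^j}\|_{p/j}\le\ell\,\big(\ell^{10}\sqrt T\big)^{j-1},\qquad 1\le j\le\ell .
\]
\end{proposition}

\begin{proof}
Call the left side $b_j$. Lemma \ref{duhamel} gives $b_1\le\ell$. Differentiating the recursion gives $Du^j=-2\cD\sum_iB(u^i,Du^{j-i})$. Using Lemma \ref{duhamel} again,
\[
K_{u^j}\le C\ell^2\sum_{i=1}^{j-1}\|B(u^i,\cdot)\|_{X\to X'}\,K_{u^{j-i}} .
\]
Apply H\"older's inequality with $\frac jp=\frac ip+\frac{j-i}p$, and then Proposition \ref{key} with $r=p/i$. This gives
\[
b_j\le C\ell^8\sqrt T\sum_{i=1}^{j-1}b_ib_{j-i}.
\]
Comparison with the Catalan numbers yields $b_j\le\ell(4C\ell^9\sqrt T)^{j-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{existT} (Existence)}\label{existS}

In this subsection the spaces and the iterates are built with
\[
T=T_0:=\ell^{-22}\ep^{-2},\qquad \gamma=1/T_0 .
\]
Put $S=\ep\max\{\nu,\ep^3\}^{-1/2}\ge1$, so that $T_*=\ell^{-44}\ep^{-2}/S$ and $T_0/T_*=\ell^{22}S$. Let
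\[
U=\sum_{j=1}^\ell\ep^{j-1}u^j .
\]
Since $\ep\ell^{10}\sqrt{T_0}=\ell^{-1}$, Proposition \ref{picard} gives $\|K_U\|_{2\ell}\le2\ell$. On $[0,T_0]$,
\[
\partial_tU+\cA U+\ep B(U,U)=\cR:=\sum_{i,j\le\ell,\ i+j>\ell}\ep^{i+j-1}B(u^i,u^j).
\]
We also introduce
\[
\theta=\frac1{2\Lambda T_*},\qquad \rho(t)=\frac1\Lambda-\theta t,\qquad
B_\rho(U,z)=\chi(t/T_*)\,e^{\rho|D|}B\big(U,e^{-\rho|D|}z\big).
\]

\step{The good event}
Let $\cG$ be the event on which the following bounds hold:
\begin{gather}
\sup_t\ \ep^{j-1}\|u^j(t)\|_{L^2}\le V\ell^{1-j}\qquad(1\le j\le\ell),\label{G1}\\
\ep\|B(U,\cdot)\|_{X\to X'}\le\ell^{-1},\qquad \ep\|B_\rho(U,\cdot)\|_{X\to X'}\le\ell^{-1},\label{G2}\\
\ep\Big|\iint(z\cdot\nabla U)\cdot z\,dx\,dt\Big|\le\ell^{-1}\|z\|_X^2\qquad\text{for all }z\in X,\label{G3}\\
\int_0^{T_*}\|U\|_{W^{4,\infty}}\,dt\le\ell^9T_* .\label{G4}
\end{gather}
We check that each quantity has $\|\cdot\|_{2\ell}$ norm at most $\ell^{-1}$ times its threshold. Markov's inequality then bounds the probability of the complement of $\cG$ by $(\ell+4)\ell^{-2\ell}\le\ell^{-\ell}$.

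For \eqref{G1}, use \eqref{crude} and Proposition \ref{picard}.

For the first bound in \eqref{G2}, Proposition \ref{key} gives $C\ep\ell^7\sqrt{T_0}=C\ell^{-4}$. The form in \eqref{G3} has a kernel bounded by $\Lambda$, which gives $C\ell^{-3}$.

The kernel of $B_\rho$ is that of $B$ multiplied by $\chi(s)e^{(1-s/2)b}$, where $s=t/T_*$ and $b=(|n|-|m|)/\Lambda\in[-1,1]$. The Fourier transform of this factor in $s$ is bounded by $C(1+\xi^2)^{-1}$, uniformly in $b$. Proposition \ref{key} is uniform in $\xi$, so Minkowski's inequality again gives $C\ell^{-4}$.

For \eqref{G4}, the Cauchy--Schwarz inequality gives $K_{U(t,x)}\le C\Lambda^2K_U$. By \eqref{scalar}, $\|U(t,x)\|_{2\ell}\le C\ell^{7/2}$ at every point. Bernstein's inequality gives $\|U\|_{W^{4,\infty}}\le C\ell^4\|U\|_{L^{2\ell}(\T)}$, and $V^{1/(2\ell)}\le C$. The norm in question is therefore at most $C\ell^{15/2}T_*$.

From now on we work on $\cG$. By \eqref{G1}, $\|\cR\|_{L^2}\le V^C\ell^{-\ell}$ and $\|U\|_{W^{1,\infty}}\le V^C$ at all times.

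\step{A Galerkin solution with exponentially small defect}
Let $\Pi$ be the projection onto $|k|\le M$, where
\[
M=\theta/\gamma=\ell^{21}S/2R,\qquad\text{so that}\quad 2\Lambda\le M\le V .
\]
Let $u^M$ solve $\partial_tu^M+\cA u^M+\ep\Pi B(u^M,u^M)=0$ with the data \eqref{data}. It exists for all $t\ge0$, by the energy inequality. On $[0,T_*]$, the field $z=e^{\rho|D|}(u^M-U)$ satisfies
\begin{equation}\label{zeq}
\partial_tz+\cA z+\theta|D|z+2\ep\Pi B_\rho(U,z)=f,\qquad z(0)=0,
\end{equation}
where $f=-e^{\rho|D|}\big(\cR+\ep\Pi B(u^M-U,u^M-U)\big)$. Since $|n|\le|k|+|m|$ on triads,
\[
\|f\|_{L^2}\le V^C\big(\ell^{-\ell}+\|z\|_{L^2}^2\big).
\]

Fix $t_1\le T_*$, replace $f$ by $f\ind_{[0,t_1]}$, and solve the linear equation \eqref{zeq} on $[0,\infty)$. Extended by zero to negative times, $e^{-\gamma t}z$ belongs to $X$. The constant coefficient part of its equation has the symbol $i\tau+\gamma+\nu|k|^2+\theta|k|$. Because $\theta|k|\ge\gamma|k|^2$ for $|k|\le M$, this symbol has modulus at least $W/\sqrt2$. Using \eqref{G2} to absorb the term with $B_\rho$, we get
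\[
\|e^{-\gamma t}z\|_X\le C\|e^{-\gamma t}f\ind_{[0,t_1]}\|_{X'} .
\]
On the range of $\Pi$, every operator in \eqref{zeq} has norm at most $V^C$. Also $\gamma T_*\le1$. Integrating \eqref{zeq} therefore gives
\[
\sup_{t\le t_1}\|z\|_{L^2}\le V^C\Big(\ell^{-\ell}+\sup_{t\le t_1}\|z\|_{L^2}^2\Big).
\]
By continuity in $t_1$, we have $\|z\|_{L^2}\le V^C\ell^{-\ell}$ on $[0,T_*]$. In particular,
\begin{equation}\label{close}
\|u^M-U\|_{L^2}+\|u^M-U\|_{W^{4,\infty}}\le V^C\ell^{-\ell},\qquad\|e^{\rho|D|}u^M\|_{L^2}\le V^C .
\end{equation}
On this interval $\rho\ge1/(2\Lambda)$. Hence the defect $\cR_M=\ep(1-\Pi)B(u^M,u^M)$ satisfies
\begin{equation}\label{defect}
\|\cR_M\|_{H^3}\le V^Ce^{-M/(2\Lambda)}\le e^{-\ell^{19}S}.
\end{equation}
As long as the smooth solution $u$ exists, $v=u-u^M$ solves
\begin{equation}\label{veq}
\partial_tv+\cA v+2\ep B(u^M,v)+\ep B(v,v)=-\cR_M,\qquad v(0)=0 .
\end{equation}
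It remains to show that \eqref{veq} amplifies the defect by at most $V^Ce^{CS}$.

\step{Stability when $\nu\le\ep^3$}
In this case $\ep T_*=\ell^{-44}S$. The usual $H^3$ energy estimate gives
\[
\frac d{dt}\|v\|_{H^3}\le C\ep\big(\|u^M\|_{W^{4,\infty}}+\|v\|_{H^3}\big)\|v\|_{H^3}+\|\cR_M\|_{H^3}.
\]
By \eqref{G4}, \eqref{close}, \eqref{defect} and a continuity argument, $\|v\|_{H^3}\le T_*e^{CS-\ell^{19}S}$ up to the time $T_*$.

\step{Stability when $\nu>\ep^3$}
Put $\Gamma=\gamma^2/\nu$. Then $\Gamma\ge\gamma\ge\nu$ and $\Gamma T_*=S$. For real $f\in L^2_{t,x}$, consider the linear problem
\begin{equation}\label{lin}
\partial_tz+\cA z+\Gamma z+2\ep B(U,z)=f,\qquad z(0)=0,
\end{equation}
on $[0,\infty)$, and extend $z$ by zero. Since $U$ has compact support in time, $z\in H^1_tL^2_x\cap L^2_tH^2_x\subset X$. In the next three displays, $\|\cdot\|$ denotes the $L^2_{t,x}$ norm.

Add $-(\gamma-\nu)\Delta z$ to both sides of \eqref{lin}. The constant coefficient part now has the symbol $i\tau+\Gamma+\gamma|k|^2$, of modulus at least $W/\sqrt2$. By \eqref{G2} and $W\ge\gamma|k|^2$,
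\[
\|z\|_X^2\le C\|f\|_{X'}^2+C\gamma^2\|\Delta z\|_{X'}^2\le C\|f\|_{X'}^2+C\gamma\|z\|\,\|\nabla z\| .
\]
The transport term drops out of the energy identity for \eqref{lin}. The stretching term is controlled by \eqref{G3}. Thus
\[
\Gamma\|z\|^2+\nu\|\nabla z\|^2\le\|f\|\,\|z\|+C\ell^{-1}\big(\|f\|_{X'}^2+\gamma\|z\|\,\|\nabla z\|\big).
\]
Since $\gamma=\sqrt{\Gamma\nu}$, the last term is absorbed by the left side, and $\|\nabla z\|\le V^C\|f\|$. Testing \eqref{lin} with $-\Delta z$, and using $\nu^{-1}\le V$, we obtain
\begin{equation}\label{linest}
\|z\|_{L^\infty_tH^1_x\cap L^2_tH^2_x}\le V^C\|f\| .
\end{equation}

Let $y(t_1)$ be the norm of $e^{-\Gamma t}v$ in $L^\infty H^1\cap L^2H^2$ over $[0,t_1]$, for $t_1\le T_*$. Apply \eqref{linest} with
\[
f=-\ind_{[0,t_1]}\,e^{-\Gamma t}\big(\cR_M+2\ep B(u^M-U,v)+\ep B(v,v)\big).
\]
By \eqref{close}, \eqref{defect} and $\|B(v,v)\|_{L^2}\le C\|v\|_{H^1}\|v\|_{H^2}$,
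\[
y\le V^C\big(e^{-\ell^{19}S}+\ell^{-\ell}y+e^Sy^2\big).
\]
By continuity, $y\le V^Ce^{-\ell^{19}S}$. Hence $\|v\|_{H^1}\le V^Ce^{S-\ell^{19}S}$ up to the time $T_*$.

\step{Final arguments}
In the first case $u$ stays bounded in $H^3$. In the second case $\nu>0$ and $u$ stays bounded in $H^1$. The standard continuation criteria show that $u$ is smooth on $[0,T_*]$. Moreover,
\begin{equation}\label{uU}
\sup_{0\le t\le T_*}\|u-U\|_{L^2}\le V^{-10}\qquad\text{on }\cG .
\end{equation}
The estimate \eqref{apriori} is proved in the next subsection. \qed

\subsection{Proof of Theorem \ref{kineticT} (The kinetic law)}

Fix $1\le t\le T_*$ and put $\kappa=\ell^{10}\ep\sqrt t\le\ell^{-12}$.

\step{Estimates on the remainder}
The iterates on $[0,t]$ do not depend on the choice of $T\ge t$. We may therefore use Proposition \ref{picard} with $T=t$. Together with \eqref{scalar} and $|n|\le\Lambda$ on the support of $u^j$, it gives
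\[
\ep^{j-1}\|u^j_\mn(t)\|_4\le C\ell^{3/2}\kappa^{j-1}.
\]
By \eqref{uU} and the bound on the probability of the complement of $\cG$,
\begin{equation}\label{expand}
\E\big[\ind_\cG|u_\mn|^2\big]=\E|U_\mn|^2+O(V^{-1})=\sum_{i,j\le\ell}\ep^{i+j-2}\,\E\big[u^i_\mn\overline{u^j_\mn}\big]+O(V^{-1}),
\end{equation}
where $V^{-1}\le\ep^6\le(\ep^2t)^2$.

The terms with $i+j$ odd vanish, by the symmetry $g\mapsto-g$. The term $i=j=1$ is
\[
e^{-2\nu|n|^2t}E_\mn=(1-2\nu|n|^2t)E_\mn+O\big((\ep^2t)^2\big).
\]
The terms with $i+j\ge4$ add up to $O(\ell^3\kappa^2)$, which proves \eqref{apriori}. Those with $i+j\ge6$ add up to
\[
O(\ell^3\kappa^4)=O\big(\ell^{43}(\ep^2t)^2\big).
\]

\step{The terms with $i+j=4$}
Suppose first that $\nu=0$. By \eqref{B}, the profiles $b^j_\mn=e^{-i\omega_\mn t}u^j_\mn$ satisfy $b^1_\mn=\sqrt{E_\mn}\,g_\mn$ and
\[
\partial_tb^2_\mn=\frac1{2\sqrt V}\sum C_{\mn\mk\mm}e^{-i\Phi t}\,\overline{b^1_\mk}\,\overline{b^1_\mm},\qquad
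\partial_tb^3_\mn=\frac1{\sqrt V}\sum C_{\mn\mk\mm}e^{-i\Phi t}\,\overline{b^2_\mk}\,\overline{b^1_\mm}.
\]
We apply Wick's formula. In each expectation, one of the three pairings would require a zero wavevector and is absent. The other two are equal. Using
\begin{equation}\label{Ft}
F_t(\Phi)=2\operatorname{Re}\int_0^t\!\int_0^se^{-i\Phi(s-s')}\,ds'\,ds ,
\end{equation}
we find
\begin{align*}
\E|b^2_\mn|^2&=\frac1{2V}\sum|C_{\mn\mk\mm}|^2E_\mk E_\mm F_t(\Phi),\\
2\operatorname{Re}\E\big[\overline{b^1_\mn}\,b^3_\mn\big]&=\frac1V\sum C_{\mn\mk\mm}\overline{C_{\mk\mm\mn}}\,E_\mn E_\mm F_t(\Phi).
\end{align*}
Here $C_{\mn\mk\mm}\overline{C_{\mk\mm\mn}}=|G|^2(\lambda_\mm-\lambda_\mk)(\lambda_\mn-\lambda_\mm)$ is real. After symmetrizing the second sum in $\mk$ and $\mm$, the total is $t\,\cC^{t,\infty}_\mn$.

For $\nu>0$, the only change is a real weight $\vartheta(s,s')$ in the integrand of \eqref{Ft}. It is a product of heat factors at wavenumbers at most $2R$. Hence $|\vartheta-1|\le C\nu t$ and $|\partial_{s'}\vartheta|\le C\nu$. Integration by parts in $s'$ shows that $F_t(\Phi)$ changes by at most
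\[
C\nu t^2\min\{t,|\Phi|^{-1}\}.
\]
By \eqref{count1} and a dyadic decomposition, for $|n|\ge\eta$ the sums change by $O(\ell^3\nu t^2)$. This contributes $O(\ell^3(\ep^2t)^2)$ to \eqref{expand}.

Part (i) now follows from Theorem \ref{bandT} with $\delta=\infty$, since $t/L\le\ep^2t$. The proof also shows that (i) holds with $\E|U_\mn(t)|^2$ on the left side.

\step{Concentration}
For $s\in\{0,t\}$, let $Z_s=V^{-1}\sum_\mn\psi_\mn|U_\mn(s)|^2$. With the spaces of Section \ref{existS},
\[
K_{Z_s}\le2V^{-1}\Lambda\|U\|_YK_U .
\]
We have $\|K_U\|_{2\ell}\le2\ell$. By \eqref{crude}, \eqref{scalar} and H\"older's inequality,
\[
\|Z_s-\E Z_s\|_\ell\le C\ell^{7/2}V^{-1/2}.
\]
So, outside an event of probability $\ell^{-\ell}$,
\[
|Z_s-\E Z_s|\le\ell^5V^{-1/2}\le\ell^5\ep^3\le\ep^2\le\ep^2t\,\mathrm{Err}(t).
\]
Here we used $\ell^{44}\le\ep^{-2}$, which follows from $T_*\ge1$. Part (i), summed against $V^{-1}\psi_\mn$, evaluates $\E Z_t-\E Z_0$. Finally, \eqref{uU} allows us to replace $U$ by $u$ on $\cG$. This proves (ii). \qed

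\begin{thebibliography}{99}
\bibitem{BMN} A. Babin, A. Mahalov and B. Nicolaenko, Global regularity of 3D rotating Navier--Stokes equations for resonant domains, \emph{Indiana Univ. Math. J.} 48 (1999).
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{Bou} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations, \emph{Geom. Funct. Anal.} 3 (1993).
\bibitem{Buc} A. Buchholz, Operator Khintchine inequality in non-commutative probability, \emph{Math. Ann.} 319 (2001).
\bibitem{BGHS} T. Buckmaster, P. Germain, Z. Hani and J. Shatah, Onset of the wave turbulence description of the longtime behavior of the nonlinear Schr\"odinger equation, \emph{Invent. Math.} 225 (2021).
\bibitem{CRG} C. Cambon, R. Rubinstein and F. S. Godeferd, Advances in wave turbulence: rapidly rotating flows, \emph{New J. Phys.} 6 (2004).
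\bibitem{CS1} B. Cheng and Z. N. Sakellaris, Near resonance approximation of rotating Navier--Stokes equations, arXiv:2110.04927.
\bibitem{CS2} B. Cheng and Z. N. Sakellaris, Near resonant approximation of the rotating stratified Boussinesq system on a 3-torus, arXiv preprint, 2022.
\bibitem{CG} C. Collot and P. Germain, On the derivation of the homogeneous kinetic wave equation, \emph{Comm. Pure Appl. Math.} 78 (2025).
\bibitem{Dav} H. Davenport, On a principle of Lipschitz, \emph{J. London Math. Soc.} 26 (1951).
\bibitem{DH1} Y. Deng and Z. Hani, On the derivation of the wave kinetic equation for NLS, \emph{Forum Math. Pi} 9 (2021).
\bibitem{DH2} Y. Deng and Z. Hani, Full derivation of the wave kinetic equation, \emph{Invent. Math.} 233 (2023).
\bibitem{DH3} Y. Deng and Z. Hani, Long time justification of wave turbulence theory, arXiv:2311.10082.
\bibitem{DIP} Y. Deng, A. Ionescu and F. Pusateri, On the wave turbulence theory of 2D gravity waves, II: propagation of randomness, arXiv:2504.14304.
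\bibitem{DNY} Y. Deng, A. R. Nahmod and H. Yue, Random tensors, propagation of randomness, and nonlinear dispersive equations, \emph{Invent. Math.} 228 (2022).
\bibitem{dS} A.-S. de Suzzoni, General remarks on the propagation of chaos in wave turbulence and application to the incompressible Euler dynamics, arXiv:2206.14744.
\bibitem{FT} C. Foias and R. Temam, Gevrey class regularity for the solutions of the Navier--Stokes equations, \emph{J. Funct. Anal.} 87 (1989).
\bibitem{Gal} S. Galtier, Weak inertial-wave turbulence theory, \emph{Phys. Rev. E} 68 (2003), 015301.
\bibitem{HT} D. Huang and J. A. Tropp, From Poincar\'e inequalities to nonlinear matrix concentration, \emph{Bernoulli} 27 (2021).
\bibitem{KY} N. Kishimoto and T. Yoneda, Global solvability of the rotating Navier--Stokes equations with fractional Laplacian in a periodic domain, arXiv:1702.07443.
\bibitem{LOTT} P. Linares, F. Otto, M. Tempelmayr and P. Tsatsoulis, A diagram-free approach to the stochastic estimates in regularity structures, \emph{Invent. Math.} 237 (2024).
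\bibitem{Lu} H. L\"u, The wave kinetic theory for quasilinear MMT equation, arXiv:2608.22710.
\bibitem{LP} F. Lust-Piquard, In\'egalit\'es de Khintchine dans $C_p$ $(1<p<\infty)$, \emph{C. R. Acad. Sci. Paris} 303 (1986).
\bibitem{Ma} X. Ma, Almost sharp wave kinetic theory of multidimensional KdV type equations with $d\ge3$, arXiv:2204.06148.
\bibitem{MBGC} E. Monsalve, M. Brunet, B. Gallet and P.-P. Cortet, Quantitative experimental observation of weak inertial-wave turbulence, \emph{Phys. Rev. Lett.} 125 (2020), 254502.
\bibitem{Pis} G. Pisier, Probabilistic methods in the geometry of Banach spaces, in \emph{Probability and Analysis}, Lecture Notes in Math. 1206, Springer, 1986.
\bibitem{SL} L. M. Smith and Y. Lee, On near resonances and symmetry breaking in forced rotating flows at moderate Rossby number, \emph{J. Fluid Mech.} 535 (2005).
\bibitem{ST} G. Staffilani and M.-B. Tran, On the wave turbulence theory for a stochastic KdV type equation, arXiv:2106.09819.
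\bibitem{Wal} F. Waleffe, The nature of triad interactions in homogeneous turbulence, \emph{Phys. Fluids A} 4 (1992).
\end{thebibliography}
\end{document}
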